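\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\mfr}{\mathfrak{m}}
\newcommand{\CODF}{\mathsf{CODF}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ext}{Ext}

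\begin{document}
\title{Smooth haystacks: a Cartan--K\"ahler theorem in the plane and undecidability in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every formally integrable $C^\infty$ system of partial differential equations in two independent variables has $C^\infty$ local solutions, and that these realize a dense open set of the formally possible jets of each finite order. The system may be nonlinear and overdetermined, and nothing is assumed about the type or multiplicity of its characteristics.

We then determine what Hanson's construction of differentially closed fields produces from smooth functions on $\Rb^m$. For $m\leq 2$ it produces a closed ordered differential field, whose theory is decidable and eliminates quantifiers. For $m\geq 3$ the theory is many-one equivalent to true second-order arithmetic.
\end{abstract}

\maketitle

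\section*{Introduction}

Differential algebra tells us when a system of differential equations is formally consistent. It says something about functions because consistent analytic systems have analytic solutions. This is the content of the Cartan--K\"ahler theorem \cite{Goldschmidt} and of Seidenberg's embedding theorem \cite{Seidenberg,PPR}. Hanson \cite{Hanson} recently gave the principle a concrete form: the meromorphic functions on dense open subsets of $\Cb$, modulo any maximal ideal, form a differentially closed field. In \cite[Sec.~4]{Hanson} he asks which first-order theories arise in this way from other sheaves, such as smooth functions or functions of several variables. He also raises the possibility of applying the model theory of differential fields to non-analytic solutions of partial differential equations. All of this depends on a question in analysis:

\begin{center}
Must a formally consistent smooth system have a smooth solution on some open set?
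\end{center}

In one variable the answer is yes, by the existence theorem for ordinary differential equations. In three variables it is no, by Lewy's example \cite{Lewy}. We settle the case of two variables. Throughout, \emph{smooth} means $C^\infty$.

\begin{defn}
A \emph{system} of order $k_0$ is a smooth submanifold $\Rc_{k_0}$ of the jet space $J^{k_0}(\Rb^m,\Rb^n)$ whose projection to $\Rb^m$ is a submersion. Inductively, $\Rc_{k+1}$ consists of the $(k+1)$-jets over $\Rc_k$ that annihilate the total derivatives of all local functions vanishing on $\Rc_k$. The system is \emph{formally integrable} if each $\Rc_{k+1}$ is a submanifold and each $\Rc_{k+1}\to\Rc_k$ is a surjective submersion.
\end{defn}

\begin{thm}\label{thm:CK}
For any formally integrable smooth system in two independent variables and any $k\geq k_0$, the set of $k$-jets of smooth local solutions contains a dense open subset of $\Rc_k$.
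\end{thm}

For example, $u_t=A(t,x,u,u_x)$ has smooth local solutions $u$ with values in $\Rb^n$ for \emph{every} smooth map $A$. To our knowledge even this case is new.

Now let $\Cc_m$ be the differential ring of smooth real-valued functions on dense open subsets of $\Rb^m$, with two functions identified when they agree on a dense open set.

\begin{thm}\label{thm:main}
Let $\mfr$ be a maximal ideal of $\Cc_m$ and let $F=\Cc_m/\mfr$.
\begin{enumerate}
\item If $m\leq 2$, then $F$ is existentially closed among ordered fields with $m$ commuting derivations, and $F(i)$ is differentially closed. In particular, the theory of the ordered differential field $F$ is decidable and $\mathrm{NIP}$, and it eliminates quantifiers.
\item If $m\geq 3$, then the theory of $F$ does not depend on $\mfr$ and is many-one equivalent to true second-order arithmetic. Its $\forall\exists$ part is already undecidable, and so is the theory of $F(i)$.
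\end{enumerate}
\end{thm}

Earlier smooth versions of the Cartan--K\"ahler theorem restrict the characteristics. In two variables, Kaki\'e treated involutive systems with real and distinct characteristics \cite{Kakie75} and elliptic systems \cite{Kakie99}. Yang \cite{Yang} treated involutive hyperbolic systems in any dimension. The difficulty in Theorem~\ref{thm:CK} comes from multiple characteristics, where solvability of the linearized equation depends on lower-order terms that themselves depend on the unknown solution.

Our way around this is to apply Hanson's construction to the infinite jet space of the equation. This gives a real closed differential field, over whose algebraic closure the linearized equation can be triangularized with fractional powers of $\partial_x$. The ordering of the field then tells us whether to solve each block forward or backward in time. The triangularization follows the method of Turrittin and Levelt \cite{Turrittin,Levelt}, and related formal results for linear partial differential equations are due to Matsumoto \cite{Matsumoto} and Grigoriev \cite{Grigoriev}. We finish with a Nash--Moser iteration that tolerates a quadratic error in the inverse, as in \cite{Moser,Zehnder,Hamilton}.

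The second half of Theorem~\ref{thm:main} uses the operators of Folland and Stein \cite{FS}, whose solvability depends on whether a parameter is an odd integer. Denef and Lipshitz \cite{DL} obtained undecidability from power series solutions at a prescribed, possibly singular, point. That source of undecidability is unavailable here, since $F$ ignores nowhere dense sets.

Section~\ref{sec:fields} constructs the fields. Section~\ref{sec:ec} reduces the positive results to an existence theorem for systems of a special form, which is proved in Section~\ref{sec:normal} and Appendix~\ref{ap:normal}. Section~\ref{sec:wild} treats $m\geq3$, and Section~\ref{sec:questions} discusses sharpness and open questions.

\section{The fields $\Cc_m/\mfr$}\label{sec:fields}

We need the construction of \cite[Secs.~1--2]{Hanson} on two kinds of space. Let $Y$ be either $\Rb^m$ or $O\times\Rb^{\mathbb N}$, where $O$ is open in a Euclidean space. In the second case, open sets and smooth functions are always required to depend on only finitely many coordinates.

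\begin{defn}
Given a maximal filter $\Uc$ of non-empty open subsets of $Y$, let $\Cc_\Uc$ be the ring of smooth real-valued functions on members of $\Uc$, modulo agreement on a member of $\Uc$.
\end{defn}

Smooth vector fields act on $\Cc_\Uc$ as derivations.

\begin{lem}\label{lem:field}$ $
\begin{enumerate}
\item If $U\in\Uc$ and $U_1,\dots,U_k$ are open subsets whose union is dense in $U$, then some $U_j$ is in $\Uc$.
\item $\Cc_\Uc$ is a real closed field, in which $f>0$ if and only if $f$ is positive on a member of $\Uc$.
\item For $Y=\Rb^m$, the fields $\Cc_\Uc$ are exactly the quotients $\Cc_m/\mfr$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Otherwise, by maximality, each $U_j$ misses a member of $\Uc$. Intersecting these members with $U$ contradicts density.

(2) Applying (1) to $\{f>0\}$, $\{f<0\}$ and the interior of $\{f=0\}$ shows that $\Cc_\Uc$ is an ordered field. Positive elements have square roots. A monic irreducible polynomial of odd degree has non-zero discriminant, so its roots are simple on a member of $\Uc$, and there its least real root is smooth.

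(3) By (1) there is a map $\Cc_m\to\Cc_\Uc$. It is onto, since a function on $U$ can be extended by $0$ outside $\overline U$. Conversely, let $\mathbf 1_U\in\Cc_m$ be $1$ on $U$ and $0$ outside $\overline U$. Given $\mfr$, the identities $\mathbf 1_U\mathbf 1_V=\mathbf 1_{U\cap V}$ and $\mathbf 1_U+\mathbf 1_{\Rb^m\setminus\overline U}=1$ show that $\Uc=\{U:\mathbf 1_U\notin\mfr\}$ is a maximal filter. If $f\in\mfr$, then its multiple $\mathbf 1_{\{f\neq0\}}$ is in $\mfr$, so $f$ is $0$ in $\Cc_\Uc$. Hence $\mfr$ is the kernel of $\Cc_m\to\Cc_\Uc$.
\end{proof}

\section{$\Cc_2/\mfr$ is existentially closed}\label{sec:ec}

\begin{defn}
A \emph{normal system} for tuples of real functions $u(t,x)$ and $v(t,x)$ is a system
\begin{equation}\label{eq:normal}
u_t=A(t,x,v,u,u_x),\qquad v_t=B(t,x,v,u),\qquad v_x=C(t,x,v,u),
\end{equation}
where $A,B,C$ are smooth on a non-empty open box $O$ with coordinates $(t,x,v,u,p)$ and satisfy
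\begin{equation}\label{eq:compat}
C_t+C_vB+C_uA=B_x+B_vC+B_up\quad\text{on }O.
\end{equation}
\end{defn}

We will prove the following in Section~\ref{sec:normal}.

\begin{thm}\label{thm:normal}
For any normal system, the union of the graphs of its smooth local solutions has non-empty interior in $(t,x,v,u)$-space.
\end{thm}

To reduce other systems to normal ones, we make a linear change of the independent variables, as is done in the analytic case in \cite{PPR}. Fix a tuple $y$ of unknowns. A \emph{jet coordinate} is a formal partial derivative $\eta$ of an entry of $y$, and $\eta_t,\eta_x$ denote its formal derivatives.

\begin{lem}\label{lem:graded}
Let $K$ be a field of characteristic $0$ and $\Gamma=\bigoplus_{r\geq r_0}\Gamma_r$ a graded $K[\tau,\xi]$-module. Suppose that $\Gamma_r$ is spanned by elements $d\eta$, one for each jet coordinate of order $r$, with $\tau\,d\eta=d\eta_t$ and $\xi\,d\eta=d\eta_x$. After a linear change of $(t,x)$ over $\Qb$, the following holds for all large $r$. There are a tuple $u$ of jet coordinates of order $r$ and a subtuple $u'$ such that $du$ is a basis of $\Gamma_r$ and $(du_x,du'_t)$ is a basis of $\Gamma_{r+1}$.
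\end{lem}
\begin{proof}
$\Gamma$ is finitely generated, so it has finitely many associated primes. Each of these other than $(\tau,\xi)$ contains $\xi+c\tau$ for at most one $c\in\Qb$. After a change of variables, none of them contains $\xi$. The kernel of $\xi$ then has no associated prime except possibly $(\tau,\xi)$, so it is finite-dimensional. Thus $\xi$ is injective on $\Gamma_r$ for large $r$. Choose a basis $du$ of $\Gamma_r$ and extend $du_x$ to a basis of $\Gamma_{r+1}=\xi\Gamma_r+\tau\Gamma_r$.
\end{proof}

\begin{defn}\label{defn:chart}
Let $z=(v,u,u_x,u'_t)$ be a tuple of distinct jet coordinates, where the entries of $v$ have order less than $r$, those of $u$ have order $r$, and $u'$ is a subtuple of $u$. A \emph{chart} assigns to each jet coordinate $\eta$ of order at most $r+1$ a smooth function $\hat\eta(t,x,z)$ on a common open box, in such a way that
\begin{enumerate}
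\item $\hat\eta=\eta$ if $\eta$ is an entry of $z$,
\item $\hat\eta$ depends only on $(t,x,v)$ if $\eta$ has order less than $r$, and only on $(t,x,v,u)$ if it has order $r$, and
\item $\widehat{\eta_s}=\partial_s\hat\eta+\partial_v\hat\eta\cdot\widehat{v_s}+\partial_u\hat\eta\cdot\widehat{u_s}$ for $s\in\{t,x\}$ and all $\eta$ of order at most $r$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:chart}
Given a chart with $r\geq1$, there is a non-empty open set of values $(t,x,v,u)$, each of which is attained by the jet of a smooth local function $y$ satisfying $\eta=\hat\eta(t,x,v,u)$ identically for all $\eta$ of order at most $r$.
\end{lem}
\begin{proof}
Freeze the coordinates $u'_t$ at constant values in the box, write $p=u_x$, and put $A=\widehat{u_t}$, $B=\widehat{v_t}$, $C=\widehat{v_x}$. By condition (3), both sides of \eqref{eq:compat} equal $\widehat{v_{tx}}$. So Theorem~\ref{thm:normal} applies. Given a solution of \eqref{eq:normal}, put $y=\hat y(t,x,v)$. Condition (3) and induction on the order show that the derivatives of $y$ up to order $r$ are the functions $\hat\eta(t,x,v,u)$.
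\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CK}]
Let $W\subseteq\Rc_k$ be open and non-empty, and choose compatible points $\mu_r\in\Rc_r$ with $\mu_k\in W$. For $r>k_0$, let $\Gamma_r$ be the cokernel of $T^*_{\mu_{r-1}}\Rc_{r-1}\to T^*_{\mu_r}\Rc_r$. It is generated by the $d\eta$ of order $r$, subject to the relations $\sum_\eta f_\eta(\mu_r)\,d\eta=0$ for $f$ vanishing on $\Rc_r$ near $\mu_r$. Total derivatives of such $f$ vanish on $\Rc_{r+1}$, so $\tau$ and $\xi$ act on $\bigoplus\Gamma_r$ as in Lemma~\ref{lem:graded}.

Take $r>k$ and $u,u'$ from that lemma, and choose jet coordinates $v$ such that $(t,x,v)$ are coordinates on $\Rc_{r-1}$ near $\mu_{r-1}$. Then $(t,x,v,u)$ and $(t,x,z)$ are local coordinates on $\Rc_r$ and $\Rc_{r+1}$. Expressing each $\eta$ in these coordinates gives a chart. Indeed, condition (3) says that the total derivatives of $\eta-\hat\eta$ vanish on $\Rc_{r+1}$.

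Shrink the box so that it lies over $W$. By Lemma~\ref{lem:chart}, the $r$-jets of solutions contain a non-empty open subset of $\Rc_r$ lying over $W$. Its image in $W$ is open, because submersions are open maps. Since $W$ was arbitrary, the theorem follows.
\end{proof}

\begin{fact}\label{fact:CODF}$ $
\begin{enumerate}
\item The existentially closed ordered fields with $m$ commuting derivations are the models of a recursively axiomatized theory $m$-$\CODF$ with quantifier elimination \cite{Singer,Tressl,Riviere,FK}. This theory is therefore complete, decidable and $\mathrm{NIP}$.
\item These fields are differentially large, and the algebraic closure of a differentially large field is differentially closed \cite{LST}.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:main} part (1)]
By Fact~\ref{fact:CODF}, we only need to prove existential closure. Let $m=2$ and write $F=\Cc_\Uc$. Suppose that finitely many differential polynomial conditions $P_j=0$, $Q_j>0$ over $F$ have a solution $\bar y$ in an ordered differential field $L\supseteq F$. Write $\bar\eta\in L$ for the value of $\eta$ at $\bar y$.

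The derivations act on the K\"ahler differentials $\Omega_{L/F}$ by $\partial(a\,db)=\partial a\,db+a\,d\partial b$ \cite{Johnson}. Let $\Omega_r$ be the $L$-span of the $d\bar\eta$ of order at most $r$, and apply Lemma~\ref{lem:graded} to $\Gamma_r=\Omega_r/\Omega_{r-1}$, with $r$ exceeding the orders of the $P_j$ and $Q_j$. Choose $v$ so that $d\bar v$ is a basis of $\Omega_{r-1}$, and put $z=(v,u,u_x,u'_t)$. Then $\bar z$ is algebraically independent over $F$. Moreover, $\bar\eta$ is algebraic over $F(\bar v)$, $F(\bar v,\bar u)$ or $F(\bar z)$ when its order is less than $r$, equal to $r$ or equal to $r+1$, respectively. For each such $\eta$ not in $z$, let $p_\eta\in F[z,\eta]$ be the corresponding minimal polynomial with denominators cleared.

Let $\Sigma$ consist of the $P_j$ and the first total derivatives of the $p_\eta$ with $\eta$ of order at most $r$. These are polynomials in the jet coordinates of order at most $r+1$, and they vanish at $\bar y$. The quotient of the polynomial ring over $F(z)$ by all the $p_\eta$ is a finite product of fields, and evaluation at $\bar y$ is projection onto one factor. Clearing denominators in the idempotent of that factor, we get a polynomial $e$ over $F$ such that $e(\bar y)\neq0$ and
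\begin{equation}\label{eq:ideal}
eg\text{ lies in the ideal generated by the }p_\eta,\text{ for every }g\in\Sigma.
\end{equation}

Now forget the derivations. The conditions $p_\eta=0$, $\partial p_\eta/\partial\eta\neq0$, $e\neq0$, $Q_j>0$ have a solution in $L$, hence also in the real closed field $F$. Choose representatives of the finitely many elements of $F$ involved. On some $U\in\Uc$, these conditions and the identities \eqref{eq:ideal} hold pointwise.

Near any point of $U$, the implicit function theorem solves the equations $p_\eta=0$ by smooth functions $\hat\eta(t,x,z)$, on a box where $e\neq0$, $\partial p_\eta/\partial\eta\neq0$ and $Q_j>0$. By \eqref{eq:ideal}, these functions annihilate $\Sigma$. Comparing the total derivatives of $p_\eta$ with the formulas of implicit differentiation gives condition (3) of Definition~\ref{defn:chart}, so we have a chart. By Lemma~\ref{lem:chart}, every non-empty open subset of $U$ contains a ball on which $P_j=0$, $Q_j>0$ has a smooth solution. The union of a maximal disjoint family of such balls is dense in $U$ and therefore belongs to $\Uc$. The solutions on these balls together define a solution in $F$.

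For $m=1$, Singer's axioms \cite{Singer} ask for a solution of one ordinary differential equation, given initial values at which the separant is non-zero and some strict inequalities hold. Such solutions exist locally, and we glue them in the same way.
\end{proof}

\section{Solving normal systems: generic jets, energy estimates, and Newton's method}\label{sec:normal}

In this section we prove Theorem~\ref{thm:normal}. Fix a normal system, with $u$ of length $n$. If $n=0$ the result is the Frobenius theorem, so assume $n\geq1$.

\subsection{The linearization at a generic jet}\label{sec:jet}

Let $Y=O\times\Rb^{\mathbb N}$, with coordinates $t,x,v,u_0=u,u_1=p,u_2,u_3,\dots$, where each $u_j$ is an $n$-tuple. The vector fields
\[
D_x=\partial_x+C\cdot\partial_v+\sum_j u_{j+1}\cdot\partial_{u_j},\qquad
D_t=\partial_t+B\cdot\partial_v+\sum_j (D_x^jA)\cdot\partial_{u_j}
\]
commute: their bracket kills $t$, $x$ and $u_j$ by construction, and it kills $v$ by \eqref{eq:compat}. Choose a maximal filter $\Uc$ on $Y$. By Lemma~\ref{lem:field}, $K=\Cc_\Uc(i)$ is an algebraically closed field with commuting derivations $D_t,D_x$.

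Let $\Ec_q$ be the skew field of formal \emph{symbols} $\sum_r c_r\partial^r$, where $c_r\in K$ and $r\in\frac1q\Zb$ is bounded above. Multiplication is determined by
\[
\partial^rc=\sum_{k\geq0}\binom rk(D_x^kc)\,\partial^{r-k}.
\]
Put $\Ec=\bigcup_q\Ec_q$. The \emph{order} of a symbol, or of a matrix of symbols, is the largest exponent that occurs. For $f,g\in\Ec$ we have $\ord(fg-gf)\leq\ord f+\ord g-1$. Acting on coefficients, $D_t$ is a derivation of $\Ec$. The next lemma is pure algebra and is proved in Appendix~\ref{ap:normal}.

\begin{lem}\label{lem:form}
For any $n\times n$ matrix $\Ac$ over $\Ec$ of order at most $1$, there are $G\in \mathrm{GL}_n(\Ec)$ and a block upper triangular matrix $\Bc$ such that
\begin{itemize}
\item $D_tG+G\Bc=\Ac G$, and
\item up to a matrix of order at most $0$, $\Bc$ is block diagonal with scalar blocks $\phi_jI$, where $\phi_j=\sum_{0<r\leq1}a_{jr}\partial^r$.
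\end{itemize}
\end{lem}

Apply this to
\[
\Ac=A_p\partial+A_u+A_v(\partial-C_v)^{-1}C_u,
\]
which comes from linearizing \eqref{eq:normal} and formally eliminating $v$. Put $H=(\partial-C_v)^{-1}C_uG$. Let $\ell\geq1$ be an integer bounding the orders of $G$, $G^{-1}$ and $H$, and let $b=2\ell+3$. Delete all terms of order less than $-b-\ell$ from $G,G^{-1},H,\Bc$, and from now on write $G,G',H,\Bc$ for the resulting finite sums. Modulo symbols of order at most $-b$,
\begin{equation}\label{eq:ids}
GG'\equiv I,\qquad(\partial-C_v)H\equiv C_uG,\qquad D_tG+G\Bc\equiv(A_p\partial+A_u)G+A_vH.
\end{equation}

These are finitely many identities in $K$. So there is a $U\in\Uc$ on which all coefficients are defined, \eqref{eq:ids} holds pointwise, and each function $\re(e^{i\pi r/2}a_{jr})$ is everywhere positive, everywhere negative or identically zero. Choose $\nu\geq1$ so that $U$ and the coefficients involve no $u_j$ with $j>\nu$. Fix $\mu\in U$. After a translation, $\mu$ lies over $t=x=0$.

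Next we extend our functions globally. Let $c$ be an entry of $A,B,C$ or a coefficient of $G,G',H,\Bc$. Replace it by $\chi c+(1-\chi)c(\mu)$, where $0\leq\chi\leq1$ is a cutoff in the variables of $c$, equal to $1$ near $\mu$ and with small compact support inside $\{|x|<1\}$. Nothing changes on some neighborhood $U'\subseteq U$ of $\mu$. Each $\re(e^{i\pi r/2}a_{jr})$ is now either identically zero or of one sign and bounded away from zero. We use the word \emph{coefficient} for these modified functions and their partial derivatives. Every coefficient is bounded, and is constant for $|x|\geq1$.

\subsection{From symbols to operators}\label{sec:operators}

Let $\Tb=\Rb/2\pi\Zb$, represented by $[-\pi,\pi]$. For small $\rho,T>0$ we will solve the system on $Q=[-T,T]\times[-\rho,\rho]$. To obtain an open set of values, we let everything depend on a parameter $\omega=(\omega_1,\omega_2)$ in the closed ball $\Bb$ of radius $\rho$ about the origin of $(v,u)$-space.

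Let $X$ be the space of (vector-valued) functions of $(\omega,t,x)\in\Bb\times[-T,T]\times\Tb$ all of whose $x$-derivatives are continuous, and let $X^1=\{h\in X:h_t\in X\}$. For $\theta\geq1$ put
\[
\|h\|_a=\sup_{\omega,t}\|h\|_{H^a(\Tb)},\qquad |h|_{a,s}=\sum_{k=0}^s\theta^{-k}\|h\|_{a+k}.
\]
A superscript $Q$ means that $\Tb$ is replaced by $[-\rho,\rho]$. Let $\Pi_\theta$ be the projection onto the Fourier modes $e^{i\xi x}$ with $|\xi|\leq\theta$.

Given a real $u\in X^1$, define $v$ for $|x|\leq\pi$ by solving ordinary differential equations:
\begin{equation}\label{eq:v}
v(0,0)=v(\mu)+\omega_1,\qquad v_t=B\ \text{ on the line }x=0,\qquad v_x=C\ \text{ everywhere}.
\end{equation}
Write $c[u]=c(t,x,v,u,u_x,u_{xx},\dots)$. Although $v$ need not be periodic, $c[u]$ is periodic for every coefficient $c$. Put
\[
\Phi(u)=u_t-A[u].
\]
Choose $\alpha\in C^\infty(\Tb)$ with $\alpha^{(j)}(0)=u_j(\mu)$ for $j\leq\nu$, and let
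\[
u^0=\alpha+\omega_2+t\,\bigl(A[\alpha+\omega_2]\bigr)\big|_{t=0}.
\]
Then $\Phi(u^0)$ vanishes at $t=0$, so $\|\Phi(u^0)\|_0=O(T)$.

\begin{defn}
A real $u\in X^1$ is \emph{$\theta$-admissible} if $\Pi_\theta(u-u^0)=u-u^0$ and $\|u-u^0\|_d+\|(u-u^0)_t\|_d\leq\delta$.
\end{defn}

Here $d$ is a large integer, specified below in terms of the data of Section~\ref{sec:jet}. We fix $\rho,\delta,T_0>0$ so small that, for $T\leq T_0$ and all admissible $u$, the jets $(t,x,v,u,u_x,\dots)$ over $Q$ lie in $U'$ and $|u-u^0|\leq\rho/4$. From now on $u$ is $\theta$-admissible. \emph{Constants implicit in $\lesssim$ may depend on the indices of the norms and on the choices made so far, but never on $u$, $\theta$ or $T\leq T_0$.}

Put $d'=d-\nu-1$. Sobolev embedding and admissibility give $|\partial_x^ju|+|\partial_x^ju_t|\lesssim\theta^{(j+1-d)_+}$. Differentiating \eqref{eq:v} gives the same bounds for $v$ and $v_t$, by induction on $j$. Since $\sum_i(j_i-d')_+\leq(\sum_ij_i-d')_+$, the chain rule gives
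\begin{equation}\label{eq:coef}
|\partial_x^jc[u]|+|\partial_x^j\partial_tc[u]|\lesssim\theta^{(j-d')_+}
\end{equation}
for each coefficient $c$. In particular $\|\Phi(u)\|_s\lesssim\theta^s$.

\begin{lem}\label{lem:defect}
On $Q$ we have $\partial_x(c[u])=(D_xc)[u]$, and for each coefficient $c$,
\[
|v_t-B[u]|+|\partial_t(c[u])-(D_tc)[u]|\lesssim\|\Phi(u)\|^Q_{\nu+1}.
\]
In particular, if $\Phi(u)=0$ on $Q$, then $(u,v)$ solves \eqref{eq:normal} on $Q$.
\end{lem}
\begin{proof}
The first claim follows from $v_x=C$. Let $e=v_t-B[u]$. It vanishes at $x=0$, and \eqref{eq:compat} gives $e_x=C_ve+C_u\Phi(u)$ on $Q$. This bounds $e$. Finally,
$\partial_t(c[u])-(D_tc)[u]=c_ve+\sum_{j\leq\nu}c_{u_j}\partial_x^j\Phi(u)$.
\end{proof}

The derivative of $\Phi$ at $u$ is
\[
Ph=h_t-A_ph_x-A_uh-A_v\dot v,
\]
where $\dot v$ solves the linearization of \eqref{eq:v}. That is, $\dot v(0,0)=0$, $\dot v_t=B_v\dot v+B_uh$ on $x=0$, and $\dot v_x=C_v\dot v+C_uh$. Gronwall's inequality and Taylor's formula give $|\dot v(t,0)|\lesssim\|h\|_1$ and
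\begin{equation}\label{eq:taylor}
\|Ph\|_0\lesssim\|h_t\|_0+\|h\|_1,\qquad\|\Phi(u+h)-\Phi(u)-Ph\|_0\lesssim\|h\|_2^2.
\end{equation}
We will take $d'\geq b$. Then Gronwall's inequality, repeated differentiation and \eqref{eq:coef} show that for integers $0\leq a\leq b$,
\begin{equation}\label{eq:ode}
|z|_{a,s}\lesssim\sup_{\omega,t}|z(t,0)|+|z_x-C_vz|_{a,s},
\end{equation}
where the norms may be taken over $[-\pi,\pi]$ or over $[-\rho,\rho]$.

Let $\Lambda^r$ multiply $e^{i\xi x}$ by $e^{i\pi r/2}\xi^r$ when $\xi\geq1$, and by $0$ when $\xi\leq0$. We use the following standard case of the pseudodifferential calculus. It follows from Taylor's formula for the multiplier and Young's inequality for Fourier coefficients.

\begin{fact}\label{fact:leibniz}
For real $a,r$ and an integer $M\geq0$, there is a $j$ such that
\[
\Bigl\|\Lambda^r(ch)-\sum_{k<M}\binom rkc^{(k)}\Lambda^{r-k}h\Bigr\|_{H^a}\leq\mathrm{const}\cdot\|c\|_{C^j}\|h\|_{H^{a+r-M}}
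\]
for all $c,h\in C^\infty(\Tb)$.
\end{fact}

For a finite sum $f=\sum c_r\partial^r$, let $\Op(f)=\sum c_r[u]\Lambda^r$. Say that an operator $R$ has \emph{order at most $r$} if $|Rh|_{a,s}\lesssim|h|_{a+r,s}$ for all $s$ and all integers $0\leq a\leq b$. The products in \eqref{eq:ids} and the commutators in Lemma~\ref{lem:energy} below involve only finitely many instances of Fact~\ref{fact:leibniz}. We choose $d$ so that $d'$ exceeds $b$ and all of the corresponding $j$.

By \eqref{eq:coef}, $\theta^{-k}\partial_x^kc[u]$ is bounded in $C^{d'}$ for every $k$. Since $\partial_x$ commutes with $\Lambda^r$, the Leibniz rule turns each estimate with $s=0$ into the same estimate for all $s$. So for the symbols in \eqref{eq:ids}:
\begin{itemize}
\item $\Op(f)$ and its $t$-derivative have order at most $\ord f$, for $f=G,G',H,\Bc$.
\item On $Q$, a product $\Op(f)\Op(g)$ equals an operator of order at most $-b$, plus $\Op$ of the terms of $fg$ of order greater than $-b$.
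\item On $Q$, $\partial_x\Op(g)=\Op(\partial g)$ and $c[u]\Op(g)=\Op(cg)$.
\end{itemize}
Here `on $Q$' means that the output is restricted to $Q$, while the input is a function on all of $\Tb$. The value of $\Op(f)h$ at a point involves the coefficients of $f$ only at that point. This is why it is enough for \eqref{eq:ids} to hold on $U'$.

\subsection{Solving the linearized equation}

\begin{lem}\label{lem:energy}
There is a linear map $W:X\to X^1$ such that $w=Wg$ satisfies
\[
w_t=\Op(\Bc)w+g,\qquad |w|_{\ell+1,s}+|w_t|_{\ell,s}\lesssim|g|_{\ell+1,s}.
\]
\end{lem}
\begin{proof}
The off-diagonal blocks have order at most $0$. By back substitution we may therefore assume that $\Bc$ is a single block, equal to $\sum_{0<r\leq1}a_r\partial^rI$ up to order $0$. Put $\beta_r=\re(e^{i\pi r/2}a_r[u])$. The operator $e^{-i\pi r/4}\Lambda^{r/2}$ is self-adjoint, and $[\Lambda^{r/2},a_r[u]]\Lambda^{r/2}$ is bounded on $L^2$ by Fact~\ref{fact:leibniz}, since $r\leq1$. Hence
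\[
\re\langle\Op(\Bc)w,w\rangle=\sum_r\int_\Tb\beta_r\,|\Lambda^{r/2}w|^2\,dx+O(\|w\|_{L^2}^2).
\]
Consider the largest $r$ for which $\beta_r$ is not identically zero, if there is one. This $\beta_r$ has a fixed sign and is bounded away from zero, so its term absorbs those with smaller $r$, up to $O(\|w\|^2_{L^2})$. After reversing time if necessary, we therefore have in all cases
\begin{equation}\label{eq:semi}
\re\langle\Op(\Bc)w,w\rangle\lesssim\|w\|_{L^2}^2.
\end{equation}

We solve with $w=0$ at $t=-T$. Put $a=\ell+1$. The function $\partial_x^jw$ satisfies the same equation, with $g$ replaced by $\partial_x^jg$ plus terms of $L^2$ norm $\lesssim\theta^{(k-d')_+}\|w\|_{H^{j-k+1}}$ for $1\leq k\leq j$. Because $d'\geq a$,
\[
(k-d')_++(j-k+1-a)_+\leq(j-a)_+.
\]
So by \eqref{eq:semi}, the energy $\mathsf e(t)=\sum_{j\leq a+s}\theta^{-2(j-a)_+}\|\partial_x^jw(t)\|^2_{L^2}$ satisfies $\mathsf e'\lesssim\mathsf e+|g|_{a,s}^2$. Gronwall's inequality bounds $w$, and the equation then bounds $w_t$.

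For existence, replace $\Op(\Bc)$ by $\Pi_N\Op(\Bc)\Pi_N$ and $g$ by $\Pi_Ng$. The solutions of these ordinary differential equations obey the same bounds, uniformly in $N$. They satisfy the original equation up to errors tending to $0$, so they are Cauchy for $\|\cdot\|_0$ by \eqref{eq:semi}. By interpolation they converge in $X$.
\end{proof}

Let $\sigma=\max(b,\nu+1)$.

\begin{prop}\label{prop:linear}
For each real $f\in X$ there is a real $h\in X^1$ such that, for all $s$,
\[
|h|_{0,s}+|h_t|_{0,s}\lesssim|f|^Q_{\sigma,s},\qquad\|Ph-f\|^Q_0\lesssim\|\Phi(u)\|^Q_\sigma\,\|f\|^Q_\sigma,
\]
provided that $T$ is smaller than a constant independent of $u$, $\theta$ and $s$.
\end{prop}
\begin{proof}
\emph{Step 1: an inverse up to a smoothing error.} Given a real $g\in X$, put $w=W\Op(G')g$ and $h=\Op(G)w$. Since $b-2=2\ell+1$,
\begin{equation}\label{eq:hbound}
|w|_{\ell+1,s}+|h|_{1,s}+|h_t|_{0,s}\lesssim|g|_{b-2,s}.
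\end{equation}
Call a linear expression in $g$ \emph{negligible} if its $|\cdot|^Q_{b,s}$ norm is $\lesssim|g|_{b-2,s}$ for all $s$. An operator of order at most $-b$ applied to $g$ or $w$ is negligible.

Extend $P$ complex-linearly, let $\dot v$ correspond to $h$, and put $z=\dot v-\Op(H)w$. By the second identity in \eqref{eq:ids}, $z_x-C_vz$ is negligible. Also $|z(t,0)|\lesssim\|w\|_{\ell+1}$. So $z$ is negligible by \eqref{eq:ode}. Now
\begin{align*}
Ph={}&\Op(G)\Op(G')g-A_vz\\
&+\bigl[(\partial_t\Op(G))+\Op(G)\Op(\Bc)-(A_p\partial_x+A_u)\Op(G)-A_v\Op(H)\bigr]w.
\end{align*}
On $Q$, replace $\partial_t\Op(G)$ by $\Op(D_tG)$. By Lemma~\ref{lem:defect}, the error has $\|\cdot\|_0^Q$ norm $\lesssim\|\Phi(u)\|^Q_{\nu+1}\|w\|_\ell$. After this replacement the second line is negligible, by the third identity in \eqref{eq:ids}. The first line is $\Lambda^0g$ plus a negligible term, by the first identity.

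The operator $P$ is real, and $2\re\Lambda^0g$ differs from $g$ by its mean over $\Tb$, which is negligible. So $E_1g=2\re h$ satisfies
\[
PE_1g=g+S_1g+Z_1g\quad\text{on }Q,
\]
where $S_1$ and $Z_1$ are real-linear, $S_1g$ is negligible, and $\|Z_1g\|_0^Q\lesssim\|\Phi(u)\|^Q_\sigma\|g\|_{b-2}$.

\emph{Step 2: making the smoothing error small.} Put $I_0g=\int_0^tg\,dt$ and $\tilde g=g-PI_0g$. The time derivative cancels in $\tilde g$, so \eqref{eq:coef} and \eqref{eq:ode} give $|\tilde g|_{b-2,s}\lesssim T|g|_{b-1,s}$. Let $\Ext$ be a linear extension operator from $[-\rho,\rho]$ to $\Tb$ that is bounded on $H^k$ for every integer $k\geq0$ \cite{Seeley}. With $E_2g=I_0g+E_1\tilde g$ and $Sg=\Ext S_1\tilde g$, we get
\[
PE_2g=g+Sg+Z_1\tilde g\quad\text{on }Q,\qquad|Sg|_{b,s}\lesssim T|g|_{b-1,s}.
\]

\emph{Step 3: removing it.} Use the case $s=0$ to choose $T$ so small that $\|Sg\|_{b-1}\leq\frac12\|g\|_{b-1}$. The Neumann series solves $g+Sg=\Ext(f|_Q)$ in the completion of $X$ for $\|\cdot\|_{b-1}$. The operator $S$ extends to the completions by continuity, and
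\[
|Sg|_{b-1,s+1}\leq2|Sg|_{b,s}\lesssim|g|_{b-1,s}.
\]
Induction on $s$ now shows that $g\in X$ and $|g|_{b-1,s}\lesssim|f|^Q_{b-1,s}$, with no further restriction on $T$. By \eqref{eq:hbound} and the bound on $Z_1$, the function $E_2g$ has the required properties.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Let $\theta_0$ be large and put $\theta_{j+1}=\theta_j^{3/2}$. Suppose that $u^j$ is $\theta_j$-admissible, and write $\varepsilon_j=\|\Phi(u^j)\|^Q_0$. Apply Proposition~\ref{prop:linear} at $u^j$ with $f=-\Phi(u^j)$, and set
\[
u^{j+1}=u^j+\Pi_{\theta_{j+1}}h.
\]
Interpolation between $L^2$ and $H^{10s}$ gives $\|f\|^Q_s\lesssim\varepsilon_j^{9/10}\theta_j^s$. Hence
\begin{equation}\label{eq:step}
\|h\|_s+\|h_t\|_s\lesssim\varepsilon_j^{9/10}\theta_j^{s+\sigma}\quad\text{for all }s.
\end{equation}
The function $\Phi(u^{j+1})$ is the sum of $Ph-f$, of $-P(1-\Pi_{\theta_{j+1}})h$, and of the Taylor remainder in \eqref{eq:taylor}. The second term has norm $\lesssim\theta_{j+1}^{1-s}\theta_j^{s+\sigma}=\theta_j^{\sigma+(3-s)/2}$ for every $s\geq1$. Therefore, for every $M$,
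\[
\varepsilon_{j+1}\lesssim\theta_j^{2\sigma+4}\varepsilon_j^{9/5}+\theta_j^{-M}.
\]
Let $\kappa\geq\kappa_0=20(\sigma+d+2)$. If $\varepsilon_j\leq\theta_j^{-\kappa}$, then $\varepsilon_{j+1}\lesssim\theta_j^{-17\kappa/10}$. So once $\theta_j$ exceeds a constant depending on $\kappa$,
\begin{equation}\label{eq:gain}
\varepsilon_j\leq\theta_j^{-\kappa}\quad\Longrightarrow\quad\varepsilon_{j+1}\leq\theta_j^{-8\kappa/5}=\theta_{j+1}^{-16\kappa/15}.
\end{equation}
Under the same hypothesis, \eqref{eq:step} gives $\|h\|_d+\|h_t\|_d\lesssim\theta_j^{-1}$.

Choose $\theta_0$ so large that \eqref{eq:gain} holds for $\kappa_0$ and all $j$, and that these last bounds sum to at most $\delta$. Then choose $T$ so small that Proposition~\ref{prop:linear} applies and $\varepsilon_0\leq\theta_0^{-\kappa_0}$. By induction, every $u^j$ is $\theta_j$-admissible and $\varepsilon_j\leq\theta_j^{-\kappa_0}$.

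Repeated use of \eqref{eq:gain} for large $j$ now shows that $\varepsilon_j=O(\theta_j^{-\kappa})$ for every $\kappa$. By \eqref{eq:step}, $u^j$ and $u^j_t$ converge in every norm $\|\cdot\|_s$. The limit $u$ and the corresponding $v$ solve \eqref{eq:normal} on $Q$, by passing to the limit in Lemma~\ref{lem:defect}. They are $C^1$ in $t$ with values in smooth functions of $x$, so \eqref{eq:normal} shows inductively that they are smooth in $(t,x)$.

Finally, the continuous map $\omega\mapsto(v,u)(t,x)-(v(\mu),u_0(\mu))$ on $\Bb$ is within $\rho/4$ of the identity when $t=x=0$. It is therefore within $\rho/2$ of the identity for all $(t,x)$ near the origin. By Brouwer's fixed point theorem, its image then contains the ball of radius $\rho/2$.
\end{proof}

\section{$\Cc_m/\mfr$ interprets arithmetic when $m\geq3$}\label{sec:wild}

For $\alpha\in\Cb$, consider the operator
\[
\Lc_\alpha=-\partial_1^2-(\partial_2+x_1\partial_3)^2+i\alpha\partial_3.
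\]
Up to a change of coordinates, this is the left-invariant operator of Folland and Stein on the three-dimensional Heisenberg group.

\begin{fact}[{\cite[Sec.~6]{FS}}]\label{fact:FS}
If $\alpha$ is not an odd integer, then $\Lc_\alpha$ has a locally integrable fundamental solution.
\end{fact}

For such $\alpha$, group convolution in the first three variables gives a smooth solution of $\Lc_\alpha u=f$ for every $f\in C_c^\infty(\Rb^m)$. The failure of local solvability at odd integers is also well known (see \cite{CR,ChK}). We need it on all open sets at once, so we include the standard Baire category argument, following \cite[Ch.~VI]{Hormander}.

\begin{lem}\label{lem:bad}
There is an $f\in C^\infty(\Rb^3,\Cb)$ such that, for every odd integer $\alpha$, the equation $\Lc_\alpha u=f$ has no smooth solution on any non-empty open set.
\end{lem}
\begin{proof}
Fix $\alpha=\pm(2k+1)$, and let $h_k$ be the Hermite function with $-h_k''(s)+s^2h_k(s)=(2k+1)h_k(s)$. For a non-zero test function $\zeta(\eta,\lambda)$ supported in $\{\pm\lambda>0\}$, the formula
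\[
\psi(x)=\iint e^{i(\eta x_2+\lambda x_3)}\,h_k\bigl(|\lambda|^{1/2}(x_1+\eta/\lambda)\bigr)\,\zeta(\eta,\lambda)\,d\eta\,d\lambda
\]
defines a non-zero Schwartz function with $\Lc_\alpha\psi=0$. Let $V$ be a ball with center $p$. For $R\geq1$, the function
\[
\psi_R(x)=\psi\bigl(R(x_1-p_1),\,R(x_2-p_2),\,R^2(x_3-p_3-p_1(x_2-p_2))\bigr)
\]
is also killed by $\Lc_\alpha$. Let $\varphi_R=\chi\psi_R$, where $\chi\in C_c^\infty(V)$ equals $1$ near $p$. As $R\to\infty$, we have $\|\varphi_R\|^2_{L^2}\asymp R^{-4}$ and $\|\varphi_R\|_{C^j}=O(R^{2j})$, while $\|\Lc_\alpha\varphi_R\|_{L^1}$ decays faster than any power of $R$.

For $N\in\mathbb N$, consider the set of $f\in C^\infty(\Rb^3,\Cb)$ such that $|\langle f,\varphi\rangle|\leq N\|\Lc_\alpha\varphi\|_{L^1}$ for all $\varphi\in C_c^\infty(V)$. It is closed, convex and symmetric. If it had an interior point, it would be a neighborhood of $0$. We would then have $\|\varphi_R\|^2_{L^2}=O(\|\varphi_R\|_{C^j}\|\Lc_\alpha\varphi_R\|_{L^1})$ for some $j$, which is false.

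By Baire's theorem, some $f$ avoids all of these sets, for all odd $\alpha$, rational balls $V$ and $N$. Since $\Lc_\alpha$ is formally self-adjoint, a smooth solution near $\overline V$ would put $f$ in one of them.
\end{proof}

Let $m\geq3$ and $F=\Cc_m/\mfr=\Cc_\Uc$. The constants of $F$ and $F(i)$ are the classes of locally constant functions. Let $\Rb^*$ be the constant field of $F$, and let $\Zb^*$ be the subring represented by integer-valued functions.

\begin{prop}\label{prop:Z}
A constant $c\in F(i)$ lies in $\Zb^*$ if and only if $\Lc_{2c+1}:F(i)\to F(i)$ is not surjective. Moreover, $\Zb^*$ is definable in $F$ by an $\exists\forall$ formula without parameters.
\end{prop}
\begin{proof}
Represent $c$ by a locally constant function. By Lemma~\ref{lem:field}, on some $U\in\Uc$ either all of its values are integers or none are.

In the first case, regard the function $f$ of Lemma~\ref{lem:bad} as a function on $\Rb^m$. It is not in the image of $\Lc_{2c+1}$, since a solution could be restricted to a three-dimensional slice of a small ball. In the second case, any smooth right-hand side agrees with a compactly supported one on small balls. Fact~\ref{fact:FS} gives solutions on these balls, and a maximal disjoint family of them gives a solution in $F(i)$.

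Elements of $F(i)$ are pairs of elements of $F$, so this defines $\Zb^*$ in $F$ using the parameter $x_1$. Any $w\in F$ with the same gradient as $x_1$ differs from $x_1$ by a locally constant real function. Using $w$ in place of $x_1$ merely translates the operator on each component, so the argument still applies, with $f$ translated accordingly. We may therefore quantify existentially over $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} part (2)]
A formula $\varphi(\bar c)$ holds in $(\Rb^*,\Zb^*,+,\cdot)$ if and only if the open set $\{x:(\Rb,\Zb,+,\cdot)\models\varphi(\bar c(x))\}$ is in $\Uc$. This follows by induction on $\varphi$, using Lemma~\ref{lem:field} for negation and choosing a witness on each connected component for existential quantifiers. So by Proposition~\ref{prop:Z}, the theory of $F$ interprets the theory of $(\Rb,\Zb,+,\cdot)$, and hence true second-order arithmetic.

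For the converse, give each formula with parameters in $\Cc_m$ a regular open truth value $\|\varphi\|\subseteq\Rb^m$, as in \cite[Sec.~3.3]{Hanson}. An equation gets the interior of the closure of the largest open set on which it holds. Connectives and quantifiers are evaluated in the complete Boolean algebra of regular open sets. Gluing witnesses on disjoint open sets shows, by induction, that $F\models\varphi$ if and only if $\|\varphi\|\in\Uc$.

If $\varphi$ has no parameters, then $\|\varphi\|$ is invariant under translations, so it is $\varnothing$ or $\Rb^m$. This observation is from \cite[Sec.~4]{Hanson}. Thus $F\models\varphi$ if and only if $\|\varphi\|=\Rb^m$, whatever $\mfr$ is. Open sets and smooth functions on them are coded by reals, so this condition translates effectively into a sentence of second-order arithmetic.

By Proposition~\ref{prop:Z}, solvability of a Diophantine equation is expressed by an $\exists\forall$ sentence about $F$. The negative solution of Hilbert's tenth problem therefore makes the $\forall\exists$ theory undecidable. Finally, $F(i)$ defines $\Zb^*$ with a parameter. Its theory is undecidable because Robinson arithmetic is finitely axiomatized and essentially undecidable.
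\end{proof}

\section{Sharpness and questions}\label{sec:questions}

Theorem~\ref{thm:CK} is local, so it holds for systems on any smooth surface. Each of its three restrictions is necessary.
\begin{itemize}
\item It fails in three variables, where Lewy's equation can have no solution on any open set \cite{Lewy}.
\item The dense open set cannot be replaced by all of $\Rc_k$. For a suitable smooth $f$, Mizohata's equation $u_t+itu_x=f$ has no solution near the origin \cite[Ch.~VI]{Hormander}.
\item Finite jets cannot be replaced by infinite ones. Smooth solutions of the Cauchy--Riemann equations are analytic, and convergent series are meager among the formal solutions.
\end{itemize}

The proof gives no description of the exceptional set. For algebraic equations, however, only finitely many algebraic operations are needed in Section~\ref{sec:jet}.

\begin{quest}
For a polynomial system in two variables, is the set of $k$-jets of smooth local solutions always semialgebraic outside a proper subvariety that can be computed from the system?
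\end{quest}

The sentences in Section~\ref{sec:wild} involve several equations and inequations at once.

\begin{quest}
Is it decidable whether a single linear operator on $\Rb^3$ with coefficients in $\Qb(i)[x_1,x_2,x_3]$ is surjective on $(\Cc_3/\mfr)(i)$?
\end{quest}

Our proofs on both sides of the dichotomy use cutoff functions.

\begin{quest}
Is there an analogue of Theorem~\ref{thm:main} for quasianalytic Denjoy--Carleman classes?
\end{quest}

\appendix

\section{A normal form for symbols}\label{ap:normal}

\begin{proof}[Proof of Lemma~\ref{lem:form}]
Regard $\Ec^n$ as a right vector space and put $\nabla y=D_ty-\Ac y$, so that $\nabla(ya)=(\nabla y)a+yD_ta$. We want a basis $G$ with $\nabla G=-G\Bc$.

Choose a maximal chain of $\nabla$-stable subspaces. It is enough to find, in each successive quotient $S$, a basis $e$ and a symbol $\phi$ of order at most $1$ such that $\nabla e=-e(\phi I+\Bc_0)$ with $\ord\Bc_0\leq0$. Lifting these bases gives a block upper triangular $\Bc$. Multiplying the $j$th block of basis vectors by $\partial^{-jk}$, with $k$ large, then makes the order of the off-diagonal blocks negative. It changes the diagonal blocks only by terms of order at most $0$.

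Fix $S$, of dimension $l$. For $\phi$ of order at most $1$, put $\nabla_\phi y=\nabla y+y\phi$. Then
\[
\nabla_\phi(ya)=(\nabla_\phi y)a+y\,\delta_\phi a,\qquad\text{where }\delta_\phi a=D_ta+a\phi-\phi a.
\]
The derivation $\delta_\phi$ does not increase order. If $\nabla_\phi e=eM$ for a basis $e$, then $\nabla_\phi$ acts on coordinates by $z\mapsto Mz+\delta_\phi z$. The operators $\nabla_\phi$ and $\nabla$ have the same stable subspaces in $S$, namely $0$ and $S$.

Let $\gamma(\phi)$ be the least $\gamma\geq0$ such that $\limsup_k\frac1k\ord\nabla_\phi^ky\leq\gamma$ for all $y\in S$. Orders are computed in a basis of $S$, and the choice of basis does not matter. On $\Ec^n$, the operator $\nabla_\phi$ raises order by at most $1$. Lifting $y$ to $\Ec^n$ shows that $\gamma(\phi)\leq1$.

Choose $q$ and a basis of $S$ in which $\nabla$ has its matrix over $\Ec_q$, and let $y$ be the first basis vector. For $\phi\in\Ec_q$ of order at most $1$, the iterates of $y$ under $\nabla_\phi$ span a non-zero stable subspace. So $y,\nabla_\phi y,\dots,\nabla_\phi^{l-1}y$ is a basis, and
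\[
\nabla_\phi^ly=\sum_{j<l}(\nabla_\phi^jy)\,a_j\qquad\text{with }a_j\in\Ec_q.
\]
Let $q'=q\,l!$ and put
\[
r=\max\Bigl(0,\ \max_{j<l}\frac{\ord a_j}{l-j}\Bigr)\in\frac1{q'}\Zb.
\]
In the basis $e_j=(\nabla_\phi^jy)\partial^{-jr}$, the matrix $M$ of $\nabla_\phi$ has entries in $\Ec_{q'}$ and order at most $r$.

If $r>0$, then $M=N\partial^r$ plus terms of lower order. Here $N$ is the companion matrix of $X^l-\sum_j\bar a_jX^j$, where $\bar a_j$ is the coefficient of $\partial^{(l-j)r}$ in $a_j$. Some $\bar a_j$ is non-zero, so $N$ has a non-zero eigenvalue. Starting from a corresponding eigenvector, each application of $\nabla_\phi$ raises order by exactly $r$. Thus $\gamma(\phi)=r$, and this also holds when $r=0$.

We may therefore choose $\phi\in\Ec_q$, of order at most $1$, to minimize $r$. If $r=0$ we are done. Suppose that $0<r\leq1$.

\emph{Case 1: $N$ has only one eigenvalue $\lambda$.} Then $\bar a_{l-1}=l\lambda\neq0$, so $r=\ord a_{l-1}\in\frac1q\Zb$. Hence $\phi'=\phi-\lambda\partial^r$ lies in $\Ec_q$ and has order at most $1$. In the basis $e$, the operator $\nabla_{\phi'}$ is the sum of $z\mapsto(N-\lambda)z\partial^r$ and an additive map that raises order by at most $r-1/q'$. The $l$th power of the first map is zero. So $\nabla_{\phi'}^l$ raises order by at most $lr-1/q'$, and $\gamma(\phi')<r$. This contradicts minimality.

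\emph{Case 2: $N$ has at least two eigenvalues.} After a change of basis over $K$, we may assume that $N=\operatorname{diag}(N_1,N_2)$, where $N_1$ and $N_2$ have no common eigenvalue. The columns of $e\binom IZ$ span a stable subspace exactly when
\[
\delta_\phi Z+M_{21}+M_{22}Z-ZM_{11}-ZM_{12}Z=0.
\]
At $Z=0$ the left side has order less than $r$. If $Z$ has negative order and $a<0$, then adding $Z_a\partial^a$ to $Z$ changes the left side by $(N_2Z_a-Z_aN_1)\partial^{a+r}$ plus terms of lower order. The map $Z_a\mapsto N_2Z_a-Z_aN_1$ is bijective, so the equation can be solved term by term over $\Ec_{q'}$. This gives a stable subspace other than $0$ and $S$, again a contradiction.
\end{proof}

\end{document}
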